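\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\VMO}{\mathrm{VMO}_{\mathrm{loc}}}

\begin{document}

\title[The sharp uniqueness class for the Muskat equation]
{On the Cauchy problem for the Muskat equation:
the sharp uniqueness class for critical initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the solution of the Muskat equation issued from any datum in the
critical space $H^{3/2}(\R)$ is unique among all distributional solutions in
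$L^2_tH^{1/2}_x$, with no energy or entropy condition. The exponent $1/2$ is
optimal: for an open and dense set of data, there are infinitely many local
solutions which are continuous in time with values in $H^s(\R)$ for every
$s<1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Consider two fluids of equal viscosity in a two-dimensional porous medium, the
heavier one lying below the graph of a function $f=f(t,x)$. In the formulation
of C\'ordoba and Gancedo~\cite{CG1}, the motion of this graph is governed by the
Muskat equation
\begin{equation}\label{M}
\partial_tf=\frac1\pi\pv\int_\R\frac{\partial_x\Delta_\alpha f}{1+(\Delta_\alpha f)^2}\dd\alpha,
\qquad
\Delta_\alpha f(t,x)=\frac{f(t,x)-f(t,x-\alpha)}{\alpha}.
\end{equation}
The scaling $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$ preserves both the
equation and the norms of $\dot W^{1,\infty}(\R)$ and $\dot H^{3/2}(\R)$, which
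are therefore called critical.

The equation keeps a meaning far below this regularity, because the integrand
in~\eqref{M} is $\partial_x\arctan(\Delta_\alpha f)$. This was used by
Constantin, C\'ordoba, Gancedo and Strain~\cite{CCGS} to define weak solutions.
For $f\in L^2(\R)$, set
\[
\Psi_f(x,z)=\frac1\pi\pv\int_\R\arctan\Big(\frac{f(y)-z}{y-x}\Big)\dd y,
\qquad \Phi(f)(x)=\Psi_f(x,f(x)),
\]
where from now on $\pv\int_\R=\lim_{R\to\infty}\int_{-R}^R$. One may add
$\arctan(z/(y-x))$ to the integrand without changing the principal value, and
the sum is bounded by $\min\{\pi,|f(y)|/|y-x|\}$. Hence
\begin{equation}\label{Psi}
\Psi_f\in C^0(\R^2),\qquad |\Psi_f|\le 2+\|f\|_{L^2}.
\end{equation}
For $f\in H^1(\R)$, the right-hand side of~\eqref{M} is the distribution
$\partial_x\Phi(f)$. We call \emph{weak solution} on $[0,T]$ with datum
$f_0\in L^2(\R)$ any function $f\in L^2((0,T)\times\R)$ such that
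\[
\int_0^T\!\!\int_\R\big(f\,\partial_t\varphi-\Phi(f)\,\partial_x\varphi\big)\dd x\dd t
+\int_\R f_0\,\varphi(0,x)\dd x=0
\]
for all $\varphi\in C_c^\infty([0,T)\times\R)$. The purpose of this paper is to
determine how much regularity a weak solution must have in order to be
determined by a critical initial datum.

Let us recall what is known about the Cauchy problem. It is locally well-posed
in $H^s(\R)$ for $s>3/2$, by the works of Matioc~\cite{Matioc}, Alazard and
Lazar~\cite{AL}, and H.~Q.~Nguyen and Pausader~\cite{NP}. Global solutions were
obtained under conditions on the slope in~\cite{CCGS}, by Deng, Lei and
Lin~\cite{DLL} and by Cameron~\cite{Cameron}, and under a smallness condition
in $\dot H^{3/2}$ by C\'ordoba and Lazar~\cite{CL}. Large graphs may turn over
in finite time~\cite{CCFGL}.

At the critical level, Alazard and Q.-H.~Nguyen~\cite{AN2} proved that every
datum in $\dot W^{1,\infty}\cap H^{3/2}$ generates a local solution, global
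under a smallness condition, which is unique in
\begin{equation}\label{class}
L^\infty\big(0,T;\dot W^{1,\infty}(\R)\cap H^{3/2}(\R)\big)\cap L^2\big(0,T;\dot H^2(\R)\big).
\end{equation}
They later removed the Lipschitz assumption. We shall use their result in the
following form.

\begin{theorem}[{\cite[Theorem 1.1]{AN3}}]\label{T:AN}
For each $f_0\in H^{3/2}(\R)$ there is $T>0$ such that~\eqref{M} has exactly one
solution with datum $f_0$ in
\[
X(T)=\Big\{g\in C^0\big([0,T];H^{3/2}(\R)\big)\,:\,
\int_0^T\!\!\int_\R\frac{g_{xx}^2}{1+g_x^2}\dd x\dd t<\infty\Big\}.
\]
There is $\eps_0>0$ such that this solution is global if
$\|f_0\|_{\dot H^{3/2}}\le\eps_0$.
\end{theorem}

Other critical spaces are treated by H.~Q.~Nguyen~\cite{HQN}, by Chen,
Q.-H.~Nguyen and Xu~\cite{CNX}, in~\cite{XCCHN}, and by Abels, Matioc and
Walker~\cite{AMW}. In all these works, uniqueness is proved among solutions
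which have at least the critical regularity. The statement closest to ours is
in~\cite{CNX}: it bounds in $L^\infty$ the difference between a Lipschitz
solution and a solution which is a small Lipschitz perturbation of a smooth
function. In the opposite direction, the underlying porous media system has
non-unique weak solutions~\cite{CFG}, even in the stable regime~\cite{FS}. In
these solutions the fluids mix, so they are not described by~\eqref{M}.

We denote by $\VMO(\R)$ the space of locally integrable functions $u$ such that,
for every $R>0$, the mean oscillation $|I|^{-1}\int_I|u-u_I|$ tends to $0$ with
$|I|$, uniformly over the intervals $I\subset[-R,R]$. Here $u_I$ is the mean of
$u$ on $I$. This space contains $C^0(\R)$ and $H^{1/2}(\R)$. We can now state
our main theorem.

\begin{theorem}\label{main}
Let $f_0\in H^{3/2}(\R)$ and let $g\in X(T)$ solve~\eqref{M} with datum $f_0$.

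$i)$ Let $0<T'\le T$, and let $f$ be a weak solution on $[0,T']$ with datum
$f_0$ such that $f(t)\in\VMO(\R)$ for almost every $t$. Then $f=g$. In
particular, $g$ is the only weak solution with datum $f_0$ in
\[
L^2\big(0,T;H^{1/2}(\R)\big),
\]
and this holds for every $T>0$ when $\|f_0\|_{\dot H^{3/2}}\le\eps_0$.

$ii)$ There is an absolute constant $a>0$ with the following property. If
$a<\|\partial_xf_0\|_{L^\infty}\le\infty$, then there are arbitrarily small
times $T'>0$ for which there exist uncountably many weak solutions with datum
$f_0$ in
\[
\bigcap_{s<1/2}C^0\big([0,T'];H^s(\R)\big).
\]
At each time, these solutions are bounded, and continuous except for at most one
jump.
\end{theorem}

We comment on the two statements and on their proofs.

$\bullet$ In statement $i)$, the competitor $f$ may have one derivative less
than the scaling requires, and it may be unbounded. Its norm in $L^2_{t,x}$ is
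the only one assumed to be finite, and no energy or entropy inequality is
imposed. In particular, the conditions on second derivatives in~\eqref{class}
and in $X(T)$ are not needed for uniqueness.

$\bullet$ The data in statement $ii)$ are those having a chord of slope larger
than $a$ in absolute value. They form an open subset of $H^{3/2}(\R)$, which is
dense because $H^{3/2}(\R)\not\subset\dot W^{1,\infty}(\R)$. Thus it contains
smooth data of arbitrarily small norm. Taken together, the two statements say
that, for $0\le s\le3/2$,
\begin{center}
\emph{uniqueness holds in $C^0_tH^s_x$ for all data in $H^{3/2}$ if and only if
$s\ge1/2$.}
\end{center}
The threshold is also sharp in the Besov scale: the solutions in $ii)$ are
bounded in $B^{1/2}_{2,\infty}$, whereas $B^{1/2}_{2,q}\subset\VMO$ for
$q<\infty$. Our constant $a$ is very large, and we do not know whether $ii)$
holds for data with small slopes.

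$\bullet$ We regard~\eqref{M} as a scalar conservation law,
$\partial_tf=\partial_x[\Psi_f(x,f)]$. Statement $i)$ is then related to the
theorem of Dafermos~\cite{Dafermos} that continuous solutions of balance laws
produce no entropy, and we use the entropies of Kru\v{z}kov~\cite{Kruzhkov}.
However, our flux is nonlocal and is not Lipschitz. We replace the method of
characteristics by a maximization over finite unions of intervals, which
requires only~\eqref{Psi}. The solutions in $ii)$ carry a non-entropic shock,
whose height we prescribe. They solve the contour equation, and we do not claim
that they describe a physical flow.

$\bullet$ Uniqueness follows from a stability estimate in which only one of the
two solutions enters the constant. It involves the following quantity.

\begin{definition}
For $g\in C^1(\R)$ and $x\ne y$, set $m=(g(y)-g(x))/(y-x)$ and
\[
q_g(x,y)=\frac1{2\pi}\,\frac{(m-g'(x))^2}{(y-x)^2(1+m^2)}.
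\]
We define
\[
Q(g)=\max\Big\{\sup_x\int_\R q_g(x,y)\dd y,\ \sup_y\int_\R q_g(x,y)\dd x\Big\}.
\]
\end{definition}

\begin{theorem}\label{T2}
Let $f,g$ be weak solutions on $[0,T]$ with data $f_0,g_0\in L^2(\R)$, and let
$\gamma\in L^1(0,T)$. Assume that, for almost every $t$,
\[
f(t)\in\VMO(\R),\qquad g(t)\in C^1(\R),\qquad Q(g(t))\le\gamma(t).
\]
Then, for almost every $t$ and all $p\in[1,\infty]$,
\[
\|f(t)-g(t)\|_{L^p}\le\exp\Big(\int_0^t\gamma(\tau)\dd\tau\Big)\|f_0-g_0\|_{L^p}.
\]
\end{theorem}

\begin{remark}
We shall see that $Q(g(t))$ has an integrable majorant for every $g\in X(T)$.
So Theorem~\ref{T2} contains statement $i)$, and shows that every critical
solution is stable in all Lebesgue norms against rough weak solutions.
\end{remark}

We prove Theorem~\ref{T2} and statement $i)$ in \S\ref{S:flux}--\S\ref{S:uniq},
and statement $ii)$ in \S\ref{S:reg}--\S\ref{S:end}.

\section{Proof}

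\subsection{A one-sided estimate for the flux}\label{S:flux}
The following inequality serves as a substitute for a comparison principle. The
point is that its right-hand side does not depend on $Z$.

\begin{lemma}\label{L:alg}
Let $\sigma>0$, $p\in\R$ and $P(Z)=(Z-p)/(\sigma^2+Z^2)$. For all $Z\neq Z_0$,
\[
\frac{P(Z)-P(Z_0)}{Z-Z_0}\ge-\frac{(Z_0-p)^2}{4\sigma^2(\sigma^2+Z_0^2)}.
\]
\end{lemma}
\begin{proof}
The left-hand side equals $(1+w)/(\sigma^2+Z^2)$ with
$w=-(Z_0-p)(Z+Z_0)/(\sigma^2+Z_0^2)$. It remains to use $1+w\ge-w^2/4$ and
$\sigma^2(Z+Z_0)^2\le(\sigma^2+Z^2)(\sigma^2+Z_0^2)$.
\end{proof}

We call \emph{figure} a finite, possibly empty, family $E$ of compact intervals
$[x_i^-,x_i^+]$ with disjoint interiors. We also write $E$ for their union,
$\#E$ for their number, and $[W]_E=\sum_i(W(x_i^+)-W(x_i^-))$.

\begin{lemma}\label{L:flux}
Let $f\in L^2(\R)$, $g\in L^2(\R)\cap C^1(\R)$ with $Q(g)<\infty$, and $k>0$.
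Set $h=f-g$, $u=h-k$ and
\[
W_k(x)=\Psi_f(x,g(x)+k)-\Psi_g(x,g(x)).
\]
For any figure $E$, with $\Sigma=(\{u>0\}\setminus E)\cup(\{u<0\}\cap E)$, we have
\[
[W_k]_E\le|\Sigma|+\frac12Q(g)\int_\R(|h|-k)_+\dd y+kQ(g)|E|.
\]
\end{lemma}
\begin{proof}
We have $W_k(x)=\frac1\pi\pv\int\Theta(x,y)\dd y$, where
\[
\Theta(x,y)=\arctan\frac{Z_0+u(y)}{y-x}-\arctan\frac{Z_0}{y-x},\qquad Z_0=g(y)-g(x).
\]
Fix a point $y$ which is not an endpoint of $E$. If $u(y)=0$ then
$\Theta(\cdot,y)=0$. Otherwise $\Theta(\cdot,y)$ tends to $0$ at $\pm\infty$,
has a jump equal to $-\pi\sgn u(y)$ at $x=y$, and is $C^1$ elsewhere. Its
derivative is $P(Z_0+u(y))-P(Z_0)$, with $\sigma=|y-x|$ and $p=g'(x)(y-x)$. By
Lemma~\ref{L:alg},
\[
\frac{\partial_x\Theta(x,y)}{u(y)}\ge-\frac\pi2q_g(x,y)\qquad(x\ne y).
\]
If $u(y)<0$, we integrate over $E$ and find
\[
[\Theta(\cdot,y)]_E\le\pi\mathbf 1_E(y)+\frac\pi2|u(y)|\int_Eq_g(x,y)\dd x.
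\]
If $u(y)>0$, we use that $[\Theta(\cdot,y)]_E$ is the opposite of the total
increment of $\Theta(\cdot,y)$ over $\R\setminus E$. This gives
\[
[\Theta(\cdot,y)]_E\le\pi\mathbf 1_{\R\setminus E}(y)+\frac\pi2u(y)\int_{\R\setminus E}q_g(x,y)\dd x.
\]
In the first case $|u|\le2k+(|h|-k)_+$, and in the second $u=(|h|-k)_+$. The
lemma follows by integrating in $y$.
\end{proof}

\subsection{Stability}
Here we prove Theorem~\ref{T2}. Fix $k_0>0$ and set
\[
\Gamma(t)=\exp\int_0^t\gamma,\qquad k(t)=k_0\Gamma(t),\qquad h=f-g,\qquad u=h-k,
\]
together with $h_0=f_0-g_0$ and $Y(t)=\int(|h(t)|-k(t))_+\dd x$. The main task
is to show that, for almost every $t$,
\begin{equation}\label{goal}
\int_\R u_+(t)\dd x\le\int_\R(h_0-k_0)_+\dd x+\frac12\int_0^t\gamma Y\dd\tau.
\end{equation}
For $n\ge1$ and $v\in L^1_{\rm loc}(\R)$, define
\[
J_n(v)=\sup\Big\{\int_Ev\dd x-\frac{\#E}{n}\,:\,E\text{ is a figure},\ \#E\le n\Big\}.
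\]
This is a truncated version of the positive variation of a primitive of $v$.
Bounded measurable sets can be approximated in measure by figures, so $J_n(v)$
increases to $\int v_+$ as $n\to\infty$.

\smallskip
\emph{Step 1: mollification.} A superscript $\eps$ denotes convolution in $x$
with a standard mollifier supported in $[-\eps,\eps]$, and $\eps$ runs through a
sequence tending to $0$. Put $W=\Phi(f)-\Phi(g)$. By~\eqref{Psi}, $|W(t,x)|$ is
bounded by an integrable function $w(t)$. For almost every $t$,
\[
h^\eps(t)=h_0^\eps+\int_0^t\partial_xW^\eps\dd\tau,
\]
and we use this formula to define $h^\eps(t)$ for all $t$. Then
$t\mapsto h^\eps(t)$ is continuous for the uniform norm, with values in the
continuous functions vanishing at infinity. Hence there is $R=R(\eps)$ such that
$u^\eps=h^\eps-k$ is negative for $|x|\ge R$ and all $t\in[0,T]$.

It follows that the supremum defining $J_n(u^\eps(t))$ may be restricted to
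figures in $[-R,R]$, that it is attained at some figure $E_\eps(t)$, and that it
is an absolutely continuous function of $t$. The intervals $I$ of $E_\eps(t)$
are pairwise disjoint, and
\begin{equation}\label{opt}
\int_Iu^\eps\dd x\ge\frac1n,\qquad u^\eps=0\text{ at the endpoints of }I.
\end{equation}
Otherwise one could improve the figure by merging two intervals, deleting one,
or moving an endpoint.

Almost every $t$ is a Lebesgue point of $W^\eps\in L^1(0,T;C^0([-R,R]))$ and a
point of differentiability of $k$ and of $J_n(u^\eps)$. The function
$\tau\mapsto J_n(u^\eps(\tau))-\int_{E_\eps(t)}u^\eps(\tau)$ is minimal at
$\tau=t$. So at such a time we have the usual envelope formula
\begin{equation}\label{env}
\frac{\mathrm d}{\mathrm dt}J_n(u^\eps)=[W^\eps]_{E_\eps}-\gamma k|E_\eps|\le2nw.
\end{equation}

\smallskip
\emph{Step 2: the limit $\eps\to0$ at a fixed time.} Fix $t$ such
that~\eqref{env} holds for all $\eps$, $h^\eps(t)$ is the mollification of
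$h(t)$, the functions $f(t),g(t)$ are in $L^2$, and the hypotheses of the
theorem hold. We omit $t$ from the notation. By~\eqref{opt}, the Cauchy--Schwarz
inequality and the bound $s-k\le s^2/(4k)$, each interval $I$ of $E_\eps$
satisfies
\[
|I|\le k^{-2}\|h\|_{L^2}^2,\qquad\int_I(h^\eps)^2\dd x\ge\frac{4k}n.
\]
Since $h^\eps\to h$ in $L^2$, the figures $E_\eps$ stay in a bounded set. Take a
subsequence which realizes the upper limit of the derivative in~\eqref{env}, and
along which $\#E_\eps$ is constant and all endpoints converge. Let $E$ be the
limiting figure.

Let $x_\eps\to x$ be one of these sequences of endpoints. By~\eqref{opt},
$f^\eps(x_\eps)=g^\eps(x_\eps)+k$, which tends to $g(x)+k$. Since $f\in\VMO$, we
deduce that
\[
\frac1{2\eps}\int_{x_\eps-\eps}^{x_\eps+\eps}|f(y)-g(x)-k|\dd y\longrightarrow0.
\]
This is the only place where the hypothesis on $f$ is used. As $\Psi_f$ is
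bounded and continuous, and $\Phi(g)$ is continuous, we obtain
$W^\eps(x_\eps)\to W_k(x)$. Lemma~\ref{L:flux} now gives
\[
\limsup_{\eps\to0}\frac{\mathrm d}{\mathrm dt}J_n(u^\eps)
=[W_k]_E-\gamma k|E|\le|\Sigma|+\frac12\gamma Y.
\]
Moreover $\int_Eu\ge\liminf J_n(u^\eps)\ge J_n(u)$, so that
\[
\int_\Sigma|u|=\int_\R u_+-\int_Eu\le e_n:=\int_\R u_+-J_n(u).
\]
Therefore $|\Sigma|\le|\{0<|u|<\lambda\}|+e_n/\lambda$ for every
$\lambda\in(0,k_0/2)$.

\smallskip
\emph{Step 3: conclusion.} By Jensen's inequality,
$J_n(u^\eps(0))\le\int(h_0-k_0)_+$. We integrate~\eqref{env} in time and apply
Fatou's lemma, with the majorant $2nw$. For almost every $t$, this yields
\[
J_n(u(t))\le\int_\R(h_0-k_0)_+\dd x
+\int_0^t\Big(\frac12\gamma Y+|\{0<|u|<\lambda\}|+\frac{e_n}\lambda\Big)\dd\tau.
\]
Both $e_n$ and $|\{0<|u|<\lambda\}|$ are bounded by
$C(k_0)\|h(\tau)\|_{L^2}^2$, which is integrable. Letting $n\to\infty$ and then
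$\lambda\to0$, we get~\eqref{goal}.

The pair $(-f,-g)$ satisfies the same hypotheses. Adding the two inequalities,
\begin{equation}\label{Y}
Y(t)\le\int_\R(|h_0|-k_0)_+\dd x+\int_0^t\gamma Y\dd\tau.
\end{equation}
Suppose first that $\gamma Y\in L^1(0,T)$ for each $k_0$. Gronwall's lemma gives
\begin{equation}\label{levels}
\int_\R\Big(\frac{|h(t)|}{\Gamma(t)}-k_0\Big)_+\dd x\le\int_\R(|h_0|-k_0)_+\dd x.
\end{equation}
For almost every $t$ this holds for all rational $k_0>0$, hence for all
$k_0\ge0$ by monotone convergence. The choices $k_0=0$ and
$k_0=\|h_0\|_{L^\infty}$ give the theorem for $p=1$ and $p=\infty$. For
$1<p<\infty$, integrate~\eqref{levels} against $p(p-1)k_0^{p-2}\dd k_0$.

This applies to the pairs $(f,0)$ and $(g,0)$, for which one can take
$\gamma=0$. Consequently $f$ and $g$ belong to $L^\infty(0,T;L^2)$. Thus $Y$ is
always bounded, $\gamma Y$ is integrable, and Theorem~\ref{T2} is proved.

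\subsection{Uniqueness for critical data}\label{S:uniq}
The factor $1+m^2$ in the definition of $q_g$ makes up for the degeneracy of the
dissipation at large slopes. It plays here the role of the null structure
of~\cite{AN3}.

\begin{lemma}\label{L:Q}
There is an absolute constant $C$ such that, for all $g\in H^2(\R)$,
\[
Q(g)\le C\big(1+\|g\|_{\dot H^{3/2}}^2\big)\int_\R\frac{g''^2}{1+g'^2}\dd x.
\]
\end{lemma}
\begin{proof}
Write $\langle s\rangle=\sqrt{1+s^2}$ and
$w=g''/\langle g'\rangle=(\arsinh g')'$. We may assume that $w\ne0$, and we set
$r=\|w\|_{L^2}^{-2}$. On an interval of length at most $r$, the oscillation of
$\arsinh g'$ is at most $1$. So the ratio of any two values of
$\langle g'\rangle=\cosh(\arsinh g')$ is at most $e$ there.

If $|x-y|\le r$, the slope $m$ is a value of $g'$ between $x$ and $y$, whence
\[
\frac{|m-g'(x)|}{\langle m\rangle}\le e\,\Big|\int_x^y|w|\Big|.
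\]
By Hardy's inequality, this region contributes at most $C\|w\|_{L^2}^2$ to each
of the two integrals defining $Q(g)$.

If $|x-y|>r$, let $m'$ be the mean of $g'$ on the interval of length $r$ which
lies between $x$ and $y$ and has $x$ as an endpoint. The embedding of
$\dot H^{1/2}$ in $\mathrm{BMO}$ gives
$|m-m'|\le C\|g\|_{\dot H^{3/2}}\log(2|x-y|/r)$. Since
$\langle g'(x)\rangle\le e\langle m'\rangle\le e\langle m\rangle+e|m-m'|$, we get
\[
\frac{|m-g'(x)|}{\langle m\rangle}\le1+e+C\|g\|_{\dot H^{3/2}}\log\frac{2|x-y|}r.
\]
This region therefore contributes at most $C(1+\|g\|_{\dot H^{3/2}}^2)/r$.
\end{proof}

Let $g\in X(T)$. For almost every $t$, the function $\arsinh g_x(t)$ is in
$H^1(\R)$. Hence $g_x(t)$ is bounded and $g(t)\in H^2(\R)$. By Lemma~\ref{L:Q},
$Q(g(t))$ has an integrable majorant, and Theorem~\ref{T2} gives statement $i)$
of Theorem~\ref{main}.

\subsection{Solutions with a jump: regularization}\label{S:reg}
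Statement $ii)$ will follow from the next proposition, which opens a jump at a
steep point of a smooth solution. We write $\omega(x)=(1+x^2)^{-1}$.

\begin{proposition}\label{P:jump}
There is an absolute constant $a\ge4$ with the following property. Let
$g\in C^\infty([0,T_0];H^\infty(\R))$ be a solution of~\eqref{M} with
$g_x(0,0)=a$. Then there is $T\in(0,T_0]$ such that, for every $c$ with
\begin{equation}\label{c}
\sqrt{\log a}\le ac\le2\sqrt{\log a},
\end{equation}
there is a weak solution on $[0,T]$ with datum $g(0)$ of the form
\[
f(t,x)=\tilde f(t,x)+ct\,\sgn(x-\xi(t)).
\]
Here $\xi$ is Lipschitz, $\tilde f$ is continuous and uniformly Lipschitz in
$x$, and $|f-g|\le3\omega$.
\end{proposition}

The lower bound in~\eqref{c} makes the jump grow faster than the perturbation
which it creates. The upper bound is what allows the two branches of the
interface to follow the ends of the jump: we shall see that they can move at a
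speed of order $a^{-1}\log a$.

From now on, $C$ denotes absolute constants, independent of $a\ge4$, and $C_g$
denotes constants which may depend on $a$ and $g$. We use a small parameter
$\delta>0$, and $o(1)$ denotes quantities which tend to $0$ as $(T,\delta)\to0$,
uniformly in all variables other than $a$ and $g$. Set
\[
\eta=\delta^2,\qquad\beta(t)=\delta+ct,\qquad\ell(t)=\frac{24\beta(t)}a,\qquad A=300a.
\]
Thus $\beta$ and $\ell$ are $o(1)$, and $\eta\le\min\{\beta,\ell\}$ for $\delta$
small.

As in~\cite{AN2}, we both add a viscosity and smooth the kernel, but we smooth
it as in the vortex blob method~\cite{Krasny}. For a bounded function $f$, let
\[
K(\alpha,Z)=\frac1\pi\frac{(\alpha,Z)}{\alpha^2+Z^2+\eta^2},\qquad
U^f(x,z)=\pv\int_\R K\big(\alpha,f(x+\alpha)-z\big)\dd\alpha.
\]
Subscripts $1,2$ denote the components of these vectors. The kernel $K$ is odd
and $|\partial_ZK|\le C/\alpha^2$. Where $f$ is differentiable, put
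\[
Nf(x)=(U^f_2-f_xU^f_1)(x,f(x))
=\frac1\pi\pv\int_\R\frac{f(x+\alpha)-f(x)-\alpha f_x(x)}{D_f}\dd\alpha,
\]
with $D_f=\alpha^2+(f(x+\alpha)-f(x))^2+\eta^2$. For $\eta=0$ one would have
$Ng=\partial_x\Phi(g)$. Setting $G(t,x)=U^{g(t)}(x,g(t,x))$, we have
\begin{equation}\label{cons}
|G|\le C_g,\qquad|g_t-Ng|\le C_g\int_\R\frac{\eta^2\dd\alpha}{\alpha^2+\eta^2}\le C_g\eta.
\end{equation}
For the first bound, subtract from the integrand the odd function equal to
$K(\alpha,\alpha g_x)$ for $|\alpha|\le1$ and to $K(\alpha,0)$ for $|\alpha|>1$.
We also record that, for $h$ bounded and differentiable at $x$,
\begin{equation}\label{diff}
\begin{gathered}
N(g+h)(x)-Ng(x)=\frac1\pi\pv\int_\R\frac{h(x+\alpha)-h(x)-\alpha h_x(x)}{D_{g+h}}\dd\alpha+\mathcal E,\\
|\mathcal E|\le C_g\int_\R\min\Big\{1,\frac1{|\alpha|}\Big\}
\min\Big\{1,\frac{|h(x+\alpha)-h(x)|}{|\alpha|}\Big\}\dd\alpha.
\end{gathered}
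\end{equation}
Indeed, the numerator in $Ng$ is bounded by $C_g\alpha^2$ times the first
minimum, and $|D_{g+h}^{-1}-D_g^{-1}|$ by $\alpha^{-2}$ times the second.

The unknowns of the approximate problem are $f$ and the center $(\xi,\zeta)$ of
the jump:
\begin{equation}\label{app}
\left\{
\begin{aligned}
&f_t-\delta f_{xx}=Nf\quad\text{for }x\ne\xi(t),\\
&f(t,\xi(t)\pm0)=f_\pm(t):=\zeta(t)\pm\beta(t),\\
&\xi'=V:=\frac1{2\beta}\int_{f_-}^{f_+}U^f_1(\xi,z)\dd z,\qquad\zeta'=G_2(t,\xi),\\
&f(0,x)=g(0,x)+\delta\sgn x,\qquad\xi(0)=0,\qquad\zeta(0)=g(0,0).
\end{aligned}
\right.
\end{equation}
The equation for $\xi$ is a regularized Rankine--Hugoniot condition.

\begin{proposition}\label{P:app}
Problem~\eqref{app} has a local solution, which can be continued in $[0,T_0]$ as
long as $\xi$, $f$ and $f_x$ remain bounded. On each side of the curve
$x=\xi(t)$, the functions $f,f_x$ are continuous up to the curve for $t\ge0$,
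and so are $f_t,f_{xx}$ for $t>0$. The derivatives $f_{xt},f_{xxx}$ are
continuous off the curve for $t>0$. Finally, $(f,f_x)\to(\pm\delta,0)$ as
$x\to\pm\infty$, locally uniformly in time.
\end{proposition}

The proof uses standard tools and is given in \S\ref{S:end}.

\subsection{A priori estimates}
Choose $\rho\in(0,1]$ such that, for $T$ small and $t\le T$,
\[
|g_x(t,x)-a|\le1\ \text{ for }|x|\le2\rho,\qquad
|g_x(t,x)-g_x(0,x)|\le\tfrac14\ \text{ for all }x.
\]
Let $\chi\in C_c^\infty((-2\rho,2\rho);[0,1])$ be equal to $1$ on $[-\rho,\rho]$,
and set
\[
\phi_-=(1-\chi)\big(g_x(0,\cdot)-\tfrac12\big),\qquad
\phi_+=\chi A+(1-\chi)\big(g_x(0,\cdot)+\tfrac12\big).
\]
Then $0\le\phi_-\le\phi_+\le A$ on $[-2\rho,2\rho]$, and $\phi_+-\phi_-=1$
elsewhere. At every point we have
\begin{equation}\label{phi}
\phi_-+\tfrac14\le g_x\le\phi_+-\tfrac14,\qquad
1+vv'\ge\tfrac34\ \text{ for }v,v'\in[\phi_-,\phi_+].
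\end{equation}
Positivity of $1+vv'$ is the condition behind the maximum principles for the
slope in~\cite{CG2,DLL,Cameron}. A localized form of it is used
in~\cite{XCCHN}.

\begin{proposition}\label{P:apriori}
Let $a$ be a large enough absolute constant. There are positive numbers
$M,T,\delta_0$ depending on $g$, with $MT\le1$, such that for $\delta\le\delta_0$
and $c$ as in~\eqref{c}, the solution of~\eqref{app} exists on $[0,T]$ and
satisfies $|\xi'|+|\zeta'|\le C_g$ and, with $h=f-g$,
\begin{gather}
|\xi|<\rho/2,\label{B1}\\
|h-\beta\sgn(x-\xi)|<2\beta,\label{B2}\\
\phi_-<f_x<\phi_+,\label{B3}\\
|h|<b:=e^{Mt}(2\delta+\omega).\label{B4}
\end{gather}
\end{proposition}

\begin{proof}
At $x=\xi$, the inequalities refer to one-sided limits. They hold at $t=0$. By
Proposition~\ref{P:app} they also hold, with a margin, for large $|x|$, locally
uniformly in time. So if they do not persist as long as the solution exists in
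$[0,T]$, there is a first time $t>0$ at which they hold in the wide sense, with
equality in one of them at some point $x$. We rule out each possibility. The
continuation criterion then gives existence on $[0,T]$.

Up to time $t$ we have $|h|\le3\beta$, and $f$ is nondecreasing on
$[-2\rho,2\rho]$. Since $6\beta/\ell=a/4$,
\begin{equation}\label{chord}
\frac a2\le\frac{f(y)-f(y')}{y-y'}\le2a
\qquad\text{if }y,y'\in[-2\rho,2\rho],\ |y-y'|\ge\ell.
\end{equation}
The setting is invariant under the rotation $(x,z)\mapsto(-x,-z)$ applied to the
graphs of $f$ and $g$, with $\chi$ replaced by $\chi(-\cdot)$. We use this
symmetry to halve the number of cases.

\smallskip
\emph{Step 1: the velocity on the jump.} We claim that, for $f_-\le z\le f_+$,
\begin{equation}\label{exp}
U^f(\xi,z)=G(t,\xi)+\int_{-\ell}^\ell K\big(\alpha,f(\xi+\alpha)-z\big)\dd\alpha+\mathcal R,
\qquad|\mathcal R_1|\le\frac C{a^2},\quad|\mathcal R_2|\le\frac Ca.
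\end{equation}
The numbers $f(\xi+\alpha)-z$ and $g(\xi+\alpha)-g(\xi)$ differ by at most
$6\beta$. If $\ell\le|\alpha|\le\rho$, every $Z$ between them satisfies
$|Z|\ge a|\alpha|/2$, so that
\[
|\partial_ZK_1|\le\frac C{a^3\alpha^2},\qquad|\partial_ZK_2|\le\frac C{a^2\alpha^2}.
\]
As $\beta/\ell=a/24$, this region contributes to $U^f-G$ a term of the size
allowed for $\mathcal R$. The region $|\alpha|>\rho$ contributes at most
$C\beta/\rho$. The contribution of $|\alpha|<\ell$ to $G$ is at most $C_g\ell$,
as one sees by subtracting $K(\alpha,\alpha g_x(\xi))$. The last two terms are
$o(1)$, hence smaller than $a^{-2}$ for $T,\delta$ small. This
proves~\eqref{exp}.

Since $\int_\R|K_1|\dd Z\le1$, it follows that $|V|\le C_g$. Together
with~\eqref{cons}, this bounds $\xi'$ and $\zeta'$, and it rules out equality
in~\eqref{B1} for $T$ small.

Below we write $F(\alpha)=f(\xi+\alpha)-f_+$. We have $F\le-2\beta$ on
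$[-\ell,0)$, while $F(+0)=0$ and $0\le F'\le A$ on $(0,\ell]$. When $F>0$,
\begin{equation}\label{avg}
\frac1{2\beta}\int_0^{2\beta}\frac{\dd s}{\alpha^2+(F+s)^2+\eta^2}\le\frac1{2\beta F}.
\end{equation}

\smallskip
\emph{Step 2: equality in~\eqref{B2}.} The function
$\tilde h=h-\beta\sgn(\cdot-\xi)$ is continuous. By symmetry, we may assume that
it reaches its minimum $-2\beta$ at $x$.

Suppose that $x=\xi$. The function $d=\tilde h(t,\xi)=\zeta-g(t,\xi)$ then
satisfies $d'\le-2c$. On the other hand, by~\eqref{cons},
\[
d'=G_2-g_t-g_xV=-g_x\,(V-G_1)+o(1).
\]
Since $\tilde h$ is minimal at $\xi$, we have
$F(\alpha)\ge g(\xi+\alpha)-g(\xi)\ge a\alpha/2$ on $(0,\ell]$. Also $K_1\le0$
for $\alpha<0$. So~\eqref{exp} and~\eqref{avg} give
\[
V-G_1\le\frac1\pi\int_0^\ell\frac{\alpha\dd\alpha}{2\beta F(\alpha)}+\frac C{a^2}\le\frac C{a^2}.
\]
Thus $d'\ge-C/a$, which contradicts~\eqref{c} for $a$ large.

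Suppose that $x\ne\xi$. Then $h_x=0$, $h_{xx}\ge0$ and $h_t\le-c$ at $(t,x)$.
In~\eqref{diff} we have $|\mathcal E|\le C_g\beta|\log\beta|=o(1)$, and hence
\[
h_t\ge\frac1\pi\int_\R\frac{h(x+\alpha)-h(x)}{D_f}\dd\alpha+o(1).
\]
The numerator is nonnegative unless $x+\alpha<\xi<x$, and then it is at least
$-2\beta$. For such $\alpha$ we have $D_f\ge4\beta^2$ if $|\alpha|\le\ell$, by
monotonicity, and $D_f\ge a^2\alpha^2/4$ if $\ell\le|\alpha|\le\rho$,
by~\eqref{chord}. Consequently
\[
h_t\ge-\frac{2\beta}\pi\Big(\frac\ell{4\beta^2}+\frac4{a^2\ell}+\frac1\rho\Big)+o(1)\ge-\frac Ca,
\]
which again contradicts~\eqref{c} for $a$ large.

\smallskip
\emph{Step 3: equality in~\eqref{B3} at an end of the jump.} By symmetry we
consider $v=f_x(t,\xi+0)$, which is $0$ or $A$. Differentiating the boundary
condition gives $f_t+vV=G_2+c$. Hence, with $U=U^f(\xi,f_+)$,
\begin{equation}\label{tip}
\delta f_{xx}(t,\xi+0)=c-(U_2-G_2)+v\,(U_1-V).
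\end{equation}

If $v=0$, the left-hand side is nonnegative. We have
$|K_2(\alpha,F)|\le1/(2\pi\beta)$ on $[-\ell,0)$. Using $F'\le A$,
$\eta\le\ell$ and $F(\ell)\ge a\ell/2$, we deduce from~\eqref{exp} that
\[
U_2-G_2\ge\frac1{\pi A}\int_0^\ell\frac{FF'}{2\ell^2+F^2}\dd\alpha-\frac Ca
\ge\frac{\log(1+a^2/8)}{600\pi a}-\frac Ca.
\]
For $a$ large this exceeds $c$, by~\eqref{c}. So the right-hand side
of~\eqref{tip} is negative, a contradiction.

If $v=A$, the left-hand side of~\eqref{tip} is nonpositive. By~\eqref{exp}, the
right-hand side is at least $c-C/a+\frac1\pi\int_{-\ell}^\ell j\dd\alpha$, where
\[
j=A\alpha\Big(\frac1{D(F)}-\frac1{2\beta}\int_0^{2\beta}\frac{\dd s}{D(F+s)}\Big)-\frac F{D(F)},
\qquad D(Z)=\alpha^2+Z^2+\eta^2.
\]
For $\alpha<0$ we have $F\le-2\beta$, so the bracket is nonpositive and $j\ge0$.
For $\alpha>0$ the bracket is nonnegative and $A\alpha\ge F\ge0$. Replacing
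$A\alpha$ by $F$ and using~\eqref{avg}, we get $j\ge-1/(2\beta)$. So the
right-hand side of~\eqref{tip} is at least $c-C/a$, which is positive for $a$
large. This is a contradiction.

The value of $a$ is now fixed.

\smallskip
\emph{Step 4: equality in~\eqref{B3} at a point $x\ne\xi$ with $|x|\le\rho$.}
Differentiating $Nf=U^f(x,f)\cdot(-f_x,1)$, one finds that $v=f_x$ satisfies
\begin{equation}\label{slope}
v_t-\delta v_{xx}+U^f_1v_x=\frac2\pi\int_\R(m-v)L(\alpha,m)\dd\alpha,
\end{equation}
where $v$ is evaluated at $(t,x)$ and
\[
m=\frac{f(x+\alpha)-f(x)}\alpha,\qquad
L(\alpha,m)=\frac{\alpha^2(1+vm)}{(\alpha^2(1+m^2)+\eta^2)^2}.
\]
The integrand is bounded by $(1+v^2)/\alpha^2$, so the region $|\alpha|>\rho$
contributes at most $C_g$ in absolute value. For $|\alpha|\le\rho$ we have
$m\ge0$. At the point $x$, the derivatives of $\phi_\pm$ vanish, so $v_x=0$.

If $v=0$, the left-hand side of~\eqref{slope} is nonpositive. The integrand is
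nonnegative for $|\alpha|\le\rho$, and by~\eqref{chord} its integral over
$[\ell,2\ell]$ is at least $1/(C_g\beta)$. This is impossible when $\beta$ is
small.

If $v=A$, the left-hand side is nonnegative. For $|\alpha|\le\rho$, the
integrand is positive only if $m>A$. The chord then crosses the jump, so
$|\alpha|m\ge2\beta$, and the integrand is at most
$2A/(\alpha m)^2\le A/(2\beta^2)$. Moreover $m\le a+1+6\beta/|\alpha|$, which
forces $|\alpha|\le12\beta/A$. These values of $\alpha$ thus contribute at most
$12/\beta$ to the integral. By~\eqref{chord}, the interval $[\ell,2\ell]$
contributes at most
\[
-\int_\ell^{2\ell}\frac{\alpha^2\,(A/2)(Aa/2)}{(6a^2\alpha^2)^2}\dd\alpha
=-\frac{300^2}{6912\,\beta}\le-\frac{13}\beta.
\]
The whole integral is at most $C_g-1/\beta$, which is negative when $\beta$ is
small. This is a contradiction.

\smallskip
\emph{Step 5: equality in~\eqref{B3} with $|x|>\rho$.} Let $(\phi,\varsigma)$ be
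$(\phi_-,1)$ or $(\phi_+,-1)$, so that $\varsigma(f_x-\phi)\ge0$ with equality at
$x$. Then $v_x=\phi'(x)$ and $\varsigma(v_t-\delta v_{xx})\le C_g$. Let
$\rho'\le\rho/2$ be a small number, depending only on $g$. Since $f$ is bounded,
the region $|\alpha|>\rho'$ gives bounded contributions to $U_1^f$ and to the
integral in~\eqref{slope}. Therefore
\begin{equation}\label{far}
\int_{-\rho'}^{\rho'}I\dd\alpha\le C_g,\qquad
I=\varsigma\Big(\frac2\pi(m-v)L(\alpha,m)-\phi'(x)K_1(\alpha,\alpha m)\Big).
\end{equation}
For $|\alpha|\le\rho'$ the chord does not cross the jump. So $|m|\le C_g$ and
\[
m-v=\varsigma\mu+\tfrac12\alpha\phi'(x)+O(\alpha^2),\qquad
\mu=\varsigma\int_0^1(f_x-\phi)(x+s\alpha)\dd s\ge0,
\]
where the constants in $O(\cdot)$ depend only on $g$. By~\eqref{phi},
$1+vm\ge1/2$ if $\rho'$ is small. With
$\varkappa=\alpha^2/(\alpha^2+\eta^2)^2$, we thus have
$L(\alpha,m)\ge\varkappa/C_g$. For bounded slopes we also have
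\[
|L|+|\partial_mL|\le C_g\varkappa,\qquad
|\partial_m(K_1(\alpha,\alpha m))|\le C_g|\alpha|\varkappa.
\]
It follows that
\[
I=\frac2\pi\mu L(\alpha,m)
+\varsigma\phi'(x)\Big(\frac\alpha\pi L(\alpha,v)-K_1(\alpha,\alpha v)\Big)
+O\big((|\alpha|\mu+\alpha^2)\varkappa\big).
\]
The second term is odd in $\alpha$, and $\alpha^2\varkappa\le1$. For $\rho'$
small, the term $|\alpha|\mu\varkappa$ is absorbed by the first one,
and~\eqref{far} gives $\int_{-\rho'}^{\rho'}\mu\varkappa\dd\alpha\le C_g$. But
\eqref{phi} and $|h|\le3\beta$ imply $\mu\ge1/4-6\beta/|\alpha|$. So
$\mu\ge1/8$ on $[48\beta,96\beta]$, and the last integral is at least
$1/(C\beta)$. This is impossible when $\beta$ is small.

\smallskip
\emph{Step 6: equality in~\eqref{B4}.} We have $x\ne\xi$, since
$3\beta<1/2\le\omega(\xi)$. By symmetry we may assume that $h(x)=b(x)$. Then
$h_x=b_x$, $h_{xx}\le b_{xx}$ and $h_t\ge Mb$ at $(t,x)$, so that
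\[
Mb\le C_g\delta+\big(Nf-N(g+b)\big)+\big(N(g+b)-Ng\big).
\]
As $MT\le1$, the function $g+b$ is bounded in $W^{2,\infty}$ independently of
$M$. We apply Lemma~\ref{L:alg} with $\sigma^2=\alpha^2+\eta^2$ and
$p=\alpha f_x(x)$, taking for $Z$ and $Z_0$ the increments of $f$ and $g+b$
between $x$ and $x+\alpha$. Here $-2b(x+\alpha)\le Z-Z_0\le0$ and
$|Z_0-p|\le C_g\min\{\alpha^2,|\alpha|\}$. Since $\omega*\omega\le C\omega$, we
obtain
\[
Nf-N(g+b)\le C_g\int_\R\omega(\alpha)\,b(x+\alpha)\dd\alpha\le C_gb(x).
\]
Next, \eqref{diff} gives $|N(g+b)-Ng|\le C_g\omega(x)$. To see this, use
$|\omega'|+|\omega''|\le C\omega$ for $|\alpha|\le1$. For $|\alpha|>1$, use
$\omega*\omega\le C\omega$ and
$|\pv\int_{|\alpha|>1}\alpha D_{g+b}^{-1}\dd\alpha|\le C_g$. Altogether
$Mb\le C_gb$, with $C_g$ independent of $M$. We choose $M$ larger than this
constant, and then $T\le1/M$ and $\delta_0$ small enough for all the preceding
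steps.
\end{proof}

\subsection{Passage to the limit}
We now prove Proposition~\ref{P:jump}. Let $(f^\delta,\xi^\delta,\zeta^\delta)$
be the solutions of~\eqref{app}. We first put the equation in conservative form,
up to a small error. For $f$ bounded and $\varphi\in C_c^\infty(\R)$, set
\[
\theta(x,y)=\arctan\frac{f(y)-f(x)}{y-x},\qquad
\mathcal B(f,\varphi)=-\frac1\pi\pv\int_\R\Big(\int_\R\varphi'(x)\theta(x,y)\dd x\Big)\dd y.
\]
For large $|y|$, the inner integral is $-y^{-1}\int\varphi'f+O(y^{-2})$. Hence
$\mathcal B(\cdot,\varphi)$ is bounded on bounded subsets of $L^\infty$, and is
continuous for bounded almost everywhere convergence. If moreover $f\in L^2$,
then $\mathcal B(f,\varphi)=-\int\varphi'\,\Phi(f)$.

\begin{lemma}\label{L:weak}
Let $t>0$, $f=f^\delta(t)$, and let $\varphi\in C_c^\infty(\R)$ be supported at
distance at least $\eps$ from $\xi=\xi^\delta(t)$. Then
\[
\Big|\int_\R\varphi\,Nf\dd x-\mathcal B(f,\varphi)\Big|\le C(g,\varphi,\eps)\,\eta.
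\]
\end{lemma}
\begin{proof}
We may assume that $\varphi$ is supported in $\{x>\xi\}$. Put $\alpha=y-x$ and
$\kappa=\eta^2/D_f$. Then $\kappa\le\kappa_0(\alpha):=\eta^2/(\alpha^2+\eta^2)$,
and $\int\kappa_0=\pi\eta$. Since
$Nf=\frac1\pi\pv\int(1-\kappa)\theta_x\dd y$, we must bound
$\iint\varphi(x)\kappa\theta_x\dd x\dd y$. By~\eqref{B3},
$|\theta_x|+|\theta_y|\le C_g/|\alpha|$. This takes care of the region $y<\xi$,
where $|\alpha|\ge\eps$.

On the quadrant $\{x,y>\xi\}$, the functions $\theta$ and $\kappa$ are symmetric
and $\theta$ is $C^1$. The integral over this quadrant is therefore
\[
\frac12\iint\varphi(x)\,\kappa\,(\theta_x+\theta_y)\dd x\dd y
+\frac12\iint(\varphi(y)-\varphi(x))\,\kappa\,\theta_y\dd x\dd y.
\]
The second integrand is $O(\kappa_0)$ and vanishes unless $x$ or $y$ is in the
support of $\varphi$, so its integral is $O(\eta)$. For fixed $\alpha$, $\kappa$
is a function of $\theta$ alone. Hence $\kappa(\theta_x+\theta_y)$ is the
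derivative in $x$ of $H_\alpha(\theta(x,x+\alpha))$, for a function $H_\alpha$
with $|H_\alpha|\le\frac\pi2\kappa_0(\alpha)$. Integrating by parts in $x$ bounds
the first integral by $C(\|\varphi'\|_{L^1}+\|\varphi\|_{L^\infty})\eta$.
\end{proof}

By Proposition~\ref{P:apriori}, the functions $\xi^\delta,\zeta^\delta$ are
uniformly Lipschitz, and the functions
$\tilde f^\delta=f^\delta-\beta\sgn(x-\xi^\delta)$ are uniformly bounded and
uniformly Lipschitz in $x$. They are also locally equicontinuous in time.
Indeed, $\tilde f^\delta(t,x)$ differs by $O(\eps)$ from its average against a
bump function supported within distance $4\eps$ of $x$ and at distance at least
$2\eps$ from $\xi^\delta(t)$. By Lemma~\ref{L:weak}, this average is Lipschitz in
time, uniformly in $\delta$, at times within $\eps/C_g$ of $t$.

So, along a sequence $\delta\to0$, the functions
$\xi^\delta,\zeta^\delta,\tilde f^\delta$ converge locally uniformly to limits
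$\xi,\zeta,\tilde f$. Set $f=\tilde f+ct\sgn(x-\xi)$. Then $f(0)=g(0)$, and
$|f-g|\le e\,\omega$ by~\eqref{B4}. In particular $f\in C^0([0,T];L^2)$. By
Lemma~\ref{L:weak}, the equation $f_t=\partial_x\Phi(f)$ holds in the sense of
distributions on each side of the curve $x=\xi(t)$.

The one-sided limits of $f$ on this curve are $f_\pm=\zeta\pm ct$, and those of
$\Phi(f)$ are $\Psi_f(\xi,f_\pm)$. It remains to check the Rankine--Hugoniot
condition
\begin{equation}\label{RH}
(f_+-f_-)\,\xi'=\Psi_f(\xi,f_-)-\Psi_f(\xi,f_+).
\end{equation}
By~\eqref{app},
\[
2\beta\,(\xi^\delta)'=\pv\int_\R\Big(\int_{f^\delta_-}^{f^\delta_+}
K_1\big(y-\xi^\delta,f^\delta(y)-z\big)\dd z\Big)\dd y.
\]
The inner integral is bounded by $1$, and it equals $2\beta/(\pi y)+O(y^{-2})$ at
infinity, uniformly in $\delta$. For $y\ne\xi$ it converges to
\[
\frac1\pi\Big(\arctan\frac{f(y)-f_-}{y-\xi}-\arctan\frac{f(y)-f_+}{y-\xi}\Big).
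\]
Since $(\xi^\delta)'$ is bounded, dominated convergence gives~\eqref{RH} for
almost every $t$. So $f$ is a weak solution, and Proposition~\ref{P:jump} is
proved.

\subsection{Non-uniqueness}
We prove statement $ii)$ of Theorem~\ref{main}, with the constant $a$ of
Proposition~\ref{P:jump}. We need the following result of
Matioc~\cite[Theorems~1.1 and~1.3]{Matioc}: for every datum in $H^s(\R)$ with
$3/2<s<2$, equation~\eqref{M} has a solution in $C^0([0,\tau];H^s(\R))$, for
some $\tau>0$, which belongs to $C^\infty((0,\tau];H^k(\R))$ for every $k$.

By assumption, some chord of $f_0$ has slope larger than $a$ in absolute value.
The same is true of $g(t)$ for $t$ small. Choose $t_1>0$, as small as we wish,
with $g(t_1)\in H^2(\R)$. By statement $i)$, $g$ coincides just after $t_1$ with
Matioc's solution. So $g$ is smooth, with values in $H^\infty(\R)$, on some
interval $[t_2,t_3]$ with $t_3$ as small as we wish. Since $g_x(t_2,\cdot)$
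vanishes at infinity, there is $x_0$ with $|g_x(t_2,x_0)|=a$.

After a translation, and a change of $g$ into $-g$ if necessary,
Proposition~\ref{P:jump} applies. It provides weak solutions $f_c$ on an
interval $[t_2,T']\subset[t_2,t_3]$ which does not depend on $c$. We extend them
by $g$ on $[0,t_2]$. They are weak solutions with datum $f_0$, and they are
pairwise distinct because $f_c(t)$ has a jump of height $2c(t-t_2)$ for $t>t_2$.

Finally, $h=f_c-g$ is bounded by $3\omega$ and is uniformly Lipschitz in $x$ on
each side of the jump. Hence
$\|h(t,\cdot+\alpha)-h(t,\cdot)\|_{L^2}^2\le C_g|\alpha|$, so that $h$ is bounded
in $B^{1/2}_{2,\infty}(\R)$. As $h\in C^0([0,T'];L^2)$, interpolation gives
$h\in C^0([0,T'];H^s)$ for all $s<1/2$. This proves statement $ii)$.

\subsection{Solvability of the regularized problem}\label{S:end}
We conclude with the proof of Proposition~\ref{P:app}. Here $\delta$ is fixed.
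The derivatives of $K$ of positive order are $O((1+\alpha^2)^{-1})$, uniformly in
$Z$, and $\pv\int K(\alpha,0)\dd\alpha=0$. Hence $U^f$ is smooth, and it is
bounded with all its derivatives on horizontal strips. Moreover $U^f$ and its
derivatives are Lipschitz functions of $f\in L^\infty$ for the uniform norm. If
$(f,f_x)\to(\pm\delta,0)$ at $\pm\infty$, then $Nf\to0$ at infinity, by dominated
convergence.

Let $\mathcal Y$ be the space of continuous functions on $[0,\infty)$ which
vanish at infinity, and let
$\mathcal X=\{u\in\mathcal Y:u'\in\mathcal Y,\ u(0)=0\}$. For $x\ge0$, set
\[
u_\pm(t,x)=f(t,\xi(t)\pm x)\mp\delta-(\zeta(t)\pm ct)e^{-x}.
\]
Then~\eqref{app} consists of the two differential equations for $\xi,\zeta$ and
of
\[
(\partial_t-\delta\partial_x^2)u_\pm
=(Nf+Vf_x)(\xi\pm x)+\big(\delta(\zeta\pm ct)-G_2(t,\xi)\mp c\big)e^{-x},
\]
with $u_\pm(t,0)=0$ and initial data in $\mathcal X$. By translation invariance,
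$V$ and $Nf(\xi\pm\cdot)$ depend only on $(t,u_+,u_-,\zeta)$. So the right-hand
sides of the four equations define a map from
$[0,T_0]\times\mathcal X^2\times\R^2$ to $\mathcal Y^2\times\R^2$ which is
Lipschitz on bounded sets.

By odd reflection, the Dirichlet heat semigroup is strongly continuous on
$\mathcal X$ and maps $\mathcal Y$ to $\mathcal X$ with norm at most
$C_\delta(1+t^{-1/2})$. The contraction principle, applied to Duhamel's formula,
gives a solution which is continuous with values in $\mathcal X^2\times\R^2$ and
can be continued as long as it is bounded. This also gives the behavior at
infinity.

The right-hand sides being bounded, $u_\pm$ and $\partial_xu_\pm$ are H\"older
continuous in $(t,x)$, uniformly for $x\ge0$ and $t$ in a compact set of positive
times. Then so are the right-hand sides. By Schauder
theory~\cite[Chapter~IV]{LSU}, $\partial_tu_\pm$ and $\partial_x^2u_\pm$ are
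H\"older continuous up to $x=0$ for $t>0$. The $x$-derivatives of the right-hand
sides are in turn H\"older continuous, and the interior Schauder estimates for
$\partial_xu_\pm$ give the continuity of $f_{xt}$ and $f_{xxx}$. This proves
Proposition~\ref{P:app}.

\end{document}
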